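# Counting without clustering: Optimal polynomial-time estimation of the number of communities via moment matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guarantees for estimating the number of communities in a network usually require that the communities can be found. When a dense network on $n$ vertices has many more than $\sqrt n$ communities, finding them is believed to be intractable, and it has been unclear how well they can be counted. Assuming the planted clique conjecture, we determine the smallest relative error attainable in polynomial time, including its exact constant. We work in the planted partition model with $n^{\alpha}$ communities, $\alpha>1/2$, whose expected sizes differ by a factor of at most $\rho$. A vanishing fraction of vertices may belong to no community. Away from a discrete set of critical exponents, the optimal error is $1/T_m\{(\rho+1)/(\rho-1)\}$, where $T_m$ is a Chebyshev polynomial whose degree is set by the signal-to-noise ratio. The problem therefore has infinitely many computational phase transitions, even where exhaustive search has vanishing error. A linear-time estimator based on vertex degrees is optimal. The result extends to all continuous additive functionals of the community sizes.

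## 1 Introduction

Many data sets record noisy evidence about which pairs of items belong together. The items may be people in a social network, records in a database, or photographs of individual animals. Often the number of groups matters more than the membership of any one of them. It is then natural to ask how accurately the groups can be counted when they are too small to be found in reasonable time.

The stochastic block model is the standard setting for this question. Consistent estimators of the number of communities have been built from goodness-of-fit tests (Lei, 2016; Jin et al., 2023), likelihood criteria (Wang and Bickel, 2017; Ma et al., 2021), and degrees (Channarond et al., 2012). These guarantees concern a fixed or slowly growing number of communities, with a signal strong enough for clustering. With polynomially many communities, there is a wide regime in which clustering is possible by exhaustive search but appears to be impossible in polynomial time (Chen and Xu, 2016; Kothari et al., 2023; Chin et al., 2025; Carpentier et al., 2025).

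Rush et al. (2023) asked what can be learned about the number and sizes of communities in such a hard regime. They studied a model whose edge probabilities are rescaled so that all communities have the same expected degree. For boundedly many communities they showed that low-degree polynomials can count no better than they can cluster, and Skeja et al. (2026) made the threshold sharp. Rush et al. also asked for hardness results that follow from planted clique, and so apply to all efficient algorithms. For the ordinary planted partition model with many communities, we know of no work that identifies the attainable accuracy under either notion of hardness.

Here we identify it for more than $\sqrt n$ communities. Vertex degrees reveal the first $m$ power sums of the community sizes, for an explicit integer $m$. Under the planted clique conjecture, no efficient algorithm has a smaller worst-case error than the best estimate based on those $m$ numbers. The optimal error is consequently an error of best polynomial approximation. As the number of communities decreases towards $\sqrt n$, this error falls to zero in infinitely many steps.

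Our arguments draw on several earlier ideas.

- The duality between polynomial approximation and moment matching is a standard tool for statistical lower bounds (Lepski et al., 1999; Cai and Low, 2011). Wu and Yang (2019) use it for support size.
- Star counts as moment estimators appear in Bickel et al. (2011).
- Hirahara and Shimizu (2024) amplify the hardness of planted clique by random self-reductions.
- Nagda and Raghavendra (2025) bound the advantage of an efficient test for one planted clique by removing its low-degree part and thinning the vertices.

The last of these is closest to our reduction. We adapt that device to compare two collections of disjoint communities, with an error small enough to be summed over polynomially many collections.

## 2 Network data and modeling assumptions

Let $p=(p_1,\dots,p_K)$ have positive entries with sum at most one. Each of $n$ vertices independently receives a label $z_i$. The label equals $l$ with probability $p_l$, and equals $0$ with the remaining probability. Vertices with label $0$ are *unaffiliated*, as in Chen and Xu (2016) and Rush et al. (2023). Given the labels, the edges are independent, with

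$$A_{ij}\sim\begin{cases}\mathrm{Bernoulli}(a),& z_i=z_j\neq0,\\ \mathrm{Bernoulli}(b),&\text{otherwise.}\end{cases}$$

We write $P_{n,p}$ for the law of the graph $A$. For a fixed $\rho>1$ and a scale $k$, the unknown vector $p$, of unknown length $K$, lies in

$$\mathcal P=\Big\{p:\ \frac1k\le p_l\le\frac\rho k\ \text{ for all } l,\quad 1-\frac1{\log n}\le\sum_l p_l\le1\Big\}.$$

The parameters $a,b,k$ are known and may depend on $n$. Throughout, for a constant $q\in(0,1/2]$, we assume

$$qa\le b<a\le1,\qquad \sup_n b<1. \tag{1}$$

Put $\lambda=(a-b)/\sqrt{b(1-b)}$. We assume $k=n^{\alpha+o(1)}$ and $\lambda^2=n^{-\gamma+o(1)}$, with $0<\alpha<1$ and $\gamma\ge0$. Constant edge probabilities correspond to $\gamma=0$. The signal-to-noise ratio is

$$\mathrm{snr}:=\frac{n\lambda^2}{k^2}=n^{-\kappa+o(1)},\qquad \kappa:=2\alpha+\gamma-1 .$$

We write $C$ for constants that do not depend on the number of vertices. By (1), $\lambda^2\le Cb$. Hence $\lambda$ is bounded and $1/b$ is at most polynomial in $n$.

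Fix continuous functions $g$ and $w>0$ on $[1,\rho]$, and define

$$G(p)=\sum_l g(kp_l),\qquad W(p)=\sum_l w(kp_l).$$

An estimator $\hat G$ *attains error* $\varepsilon>0$ if

$$\sup_{p\in\mathcal P}P_{n,p}\{|\hat G-G(p)|>\varepsilon W(p)\}\to0 .$$

The choice $g=w=1$ gives relative error for the number of communities. The choice $g(x)=-x\log x$, $w(x)=x$ gives additive error for the entropy of the normalized vector $p$, which equals $\log k+G(p)/k+o(1)$.

A procedure is *efficient* if it is computed by randomized circuits of polynomial size. This includes all randomized polynomial-time algorithms. Real constants are stored to polynomially many bits, and we suppress the exponentially small rounding errors. For a law $Q$ and a test $\tau$, we write $Q(\tau)$ for the acceptance probability.

Let $Q_0$ be the Erdős–Rényi law on $N$ vertices with edge probability $q$. Let $Q_s$ be the law obtained by planting a clique on a uniformly random set of $s$ vertices. Our only complexity assumption is the following nonuniform form of the usual conjecture.

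**Planted clique conjecture ($\mathrm{PC}_q$).** *For every $\delta\in(0,1/2)$ and every efficient sequence of tests $\tau_N$,*

$$\limsup_{N\to\infty}\big\{Q_{\lfloor N^{1/2-\delta}\rfloor}(\tau_N)-Q_0(\tau_N)\big\}<1 .$$

When $a\le2b$, we may take the classical value $q=1/2$.

## 3 Estimating the number of communities

### 3.1 An estimator based on degrees

Define the normalized power sums $M_v=k^{v-1}\sum_l p_l^v$ and the approximation error

$$E_m(g,w):=\min_{c_1,\dots,c_m}\ \max_{1\le x\le\rho}\frac{|g(x)-\sum_{v=1}^m c_vx^v|}{w(x)} . \tag{2}$$

For the minimizing coefficients, $k\sum_v c_vM_v$ is within $E_m(g,w)W(p)$ of $G(p)$. It remains to estimate the $M_v$.

Split the vertices into fixed sets $V_1$ and $V_2$, with $|V_2|=n':=\lfloor n/2\rfloor$. For $i\in V_1$ and $r\ge1$, let

$$U_{i,r}=\binom{n'}r^{-1}\sum_{S\subseteq V_2,\ |S|=r}\ \prod_{j\in S}(A_{ij}-b).$$

If $i$ has $d_i$ neighbors in $V_2$, the sum equals $\sum_{t=0}^r\binom{d_i}t\binom{n'-d_i}{r-t}(1-b)^t(-b)^{r-t}$. So these statistics can be computed in one pass through the edges. Set

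$$\hat M_1=1,\qquad \hat M_{r+1}=\Big(\frac k{a-b}\Big)^r\frac1{|V_1|}\sum_{i\in V_1}U_{i,r},\qquad \hat G_m=k\sum_{v=1}^m c_v\hat M_v .$$

**Proposition 1.** *If $m\ge1$ and $(m-1)\kappa<1$, then $\hat G_m$ attains every error $\varepsilon>E_m(g,w)$.*

By the Weierstrass theorem, $E_m(g,w)\to0$ as $m\to\infty$. Thus every positive error is attainable in linear time when $\kappa\le0$. Proofs of all propositions are in Appendix A.

### 3.2 Accounting for computation

The estimator $\hat G_m$ ignores almost all of the structure of the graph. Our next result shows that this structure cannot be used efficiently to reduce the error.

**Proposition 2.** *Let $\alpha>1/2$, $m\kappa>1$ and $0<\varepsilon<E_m(g,w)$. Then*

$$\liminf_{n\to\infty}\ \sup_{p\in\mathcal P}P_{n,p}\{|\hat G-G(p)|>\varepsilon W(p)\}\ge\frac12$$

*in each of the following cases:*

*(i) $\mathrm{PC}_q$ holds and $\hat G$ is efficient;*

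*(ii) $\alpha+\gamma>1$ and $\hat G$ is arbitrary.*

The proof moves between two elements of $\mathcal P$ by replacing boundedly many communities at a time. This takes order $k$ steps, so each must change the acceptance probability of a test by $o(1/k)$.

Ordinary planted clique hardness does not give this bound directly. For constant $a$ and $b$, the edge count already detects one additional community with advantage of order $n/k^2\gg1/k$. We instead use replacements that preserve $m$ power sums. We show that the advantage of every efficient test is then at most $\lambda^m(\sqrt n/k)^{m+1}$, up to logarithmic factors and a negligible term.

In the regime $\alpha+\gamma<1$, the obstruction is purely computational.

**Proposition 3.** *If $\alpha+\gamma<1$, an estimator based on exhaustive search attains every error $\varepsilon>0$.*

## 4 Optimal error and phase transitions

Let $\varepsilon_{\rm eff}$ be the infimum of the errors attained by efficient estimators. Let $\varepsilon_{\rm all}$ be the infimum over all estimators.

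**Theorem 4.** *Let $\alpha>1/2$, suppose that $1/\kappa$ is not an integer, and put $m=\lceil1/\kappa\rceil$. Under $\mathrm{PC}_q$,*

$$\varepsilon_{\rm eff}=E_m(g,w).$$

*Unconditionally, $\varepsilon_{\rm all}=0$ if $\alpha+\gamma<1$, and $\varepsilon_{\rm all}=E_m(g,w)$ if $\alpha+\gamma>1$. For the relative error in the number of communities,*

$$E_m(1,1)=\frac1{T_m\big(\frac{\rho+1}{\rho-1}\big)}=\frac2{R^m+R^{-m}},\qquad R=\frac{\sqrt\rho+1}{\sqrt\rho-1}. \tag{3}$$

Since $(m-1)\kappa<1<m\kappa$, the first two statements follow from Propositions 1–3. For (3), note that $1-\sum_{v=1}^m c_vx^v$ ranges over all polynomials of degree at most $m$ that equal one at the origin. Among these, the rescaled Chebyshev polynomial has the least maximum modulus on $[1,\rho]$.

As an illustration, take constant $a$ and $b$ and let $\rho=9$. Without data, the best relative error is $0.8$. With unlimited computation it is zero for every $\alpha<1$. For efficient estimators it jumps at each $\alpha=(j+1)/(2j)$, $j\ge2$.

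| Range of $\alpha$ | $m$ | Optimal efficient relative error |
|---|---|---|
| $(3/4,\,1)$ | 2 | $8/17\approx0.471$ |
| $(2/3,\,3/4)$ | 3 | $16/65\approx0.246$ |
| $(5/8,\,2/3)$ | 4 | $32/257\approx0.125$ |
| $(3/5,\,5/8)$ | 5 | $64/1025\approx0.062$ |
| $\vdots$ | $\vdots$ | $\vdots$ |
| $(0,\,1/2]$ | arbitrarily large | $0$ |

## 5 Fewer communities and exact partitions

Our reduction requires $\alpha>1/2$, and it uses the unaffiliated vertices to hide the communities being replaced. Neither condition is needed for a lower bound against low-degree polynomials.

**Proposition 5.** *Let $0<\alpha<1$, $m\kappa>1$, $\sup_na<1$ and $\delta\in(0,1)$. Let $p,p'$ have entries at most $\rho/k$, sums at most one, and equal power sums of orders $2,\dots,m$. Then every polynomial $f$ in the entries of $A$ of degree at most $(\log n)^{2-\delta}$ satisfies*

$$|\mathbb E_pf-\mathbb E_{p'}f|\le n^{(1-m\kappa)/2+o(1)}\sqrt{\mathrm{var}_{p'}f}.$$

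This applies, for every $\alpha$, to the pair constructed in the proof of Proposition 2. For suitable $k$ it also applies to the same construction with no unaffiliated vertices. It is evidence, though not a proof, that the formula for $\varepsilon_{\rm eff}$ holds in these cases too.

## 6 Discussion

We have determined how accurately more than $\sqrt n$ communities can be counted in polynomial time. The answer lies strictly between ignorance and consistency whenever $0<\kappa<1$, and vertex degrees suffice to attain it.

Several cases remain open. When $1/\kappa$ is an integer $m$, we show only that $E_{m+1}\le\varepsilon_{\rm eff}\le E_m$. For $\alpha\le1/2$, and for exact partitions, our lower bound covers only low-degree polynomials. Our estimator uses the values of $a$ and $b$, and we have not determined the cost of estimating them. Finally, when $a/b$ grows polynomially, denser subgraphs become useful for clustering (Carpentier et al., 2025), and they may help with counting as well.

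# Appendix

## A Additional results and proofs

We identify a graph $H$ with its edge set. We write $|H|$ for its number of edges and $v(H)$ for the number of vertices they touch. Let

$$\mu_H(p)=\prod_{H'}\sum_l p_l^{\,v(H')},$$

where the product runs over the connected components $H'$ of $H$. This is the probability that every edge of $H$ lies within a community. Conditioning on the labels gives

$$\mathbb E_p\prod_{e\in H}(A_e-b)=(a-b)^{|H|}\mu_H(p). \tag{A.1}$$

### Proof of Proposition 1

Let $N_l$ be the number of vertices in $V_2$ with label $l$. Since $n/k$ grows polynomially, Chernoff's bound shows that with probability tending to one, uniformly over $\mathcal P$,

$$|N_l/(n'p_l)-1|\le(k/n)^{1/3}\quad\text{for all } l.$$

Condition on labels in $V_2$ with this property, and fix $1\le r\le m-1$. The variables $U_{i,r}$, $i\in V_1$, are then independent and identically distributed.

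Given $z_i=l\ne0$, the factors $A_{ij}-b$ are independent with means $(a-b)\mathbf 1(z_j=l)$. So $U_{i,r}$ has mean

$$(a-b)^r\binom{N_l}r\Big/\binom{n'}r=\{1+o(1)\}(a-b)^rp_l^r .$$

Given $z_i=0$, its mean is zero. Hence $\hat M_{r+1}$ has conditional mean $M_{r+1}+o(1)$.

For the variance, expand $U_{i,r}^2$ as a sum over pairs $S,S'$, and let $t=|S\cap S'|$. Given $z_i$, a pair contributes zero unless all $2(r-t)$ vertices of $S\triangle S'$ lie in the community of $i$. There are at most $n^t(Cn/k)^{2(r-t)}$ such pairs. Each contributes at most $(Cb)^t(a-b)^{2(r-t)}$, because $\mathbb E(A_{ij}-b)^2\le a+b^2\le Cb$. The conditional variance of $\hat M_{r+1}$ is therefore at most

$$\frac Cn\Big\{\frac k{n(a-b)}\Big\}^{2r}\sum_{t=0}^r(nb)^t\Big\{\frac{n(a-b)}k\Big\}^{2(r-t)}\le\frac Cn\sum_{t=0}^r\mathrm{snr}^{-t}.$$

This tends to zero because $r\kappa<1$. Also $|\hat M_1-M_1|\le1/\log n$. Thus

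$$|\hat G_m-G(p)|\le E_m(g,w)W(p)+o_P(k)$$

uniformly over $\mathcal P$. Finally, $W(p)\ge k\min w/(2\rho)$ for large $n$. ∎

### Proof of Proposition 2

We need three lemmas. The first constructs the two collections of communities that we will exchange.

**Lemma 1.** *If $0<\varepsilon<E_m(g,w)$, there are finite vectors $x,y$ with entries in $[1,\rho]$ such that $\sum_lx_l^v=\sum_ly_l^v$ for $v=1,\dots,m$, and*

$$\Big|\sum_lg(x_l)-\sum_lg(y_l)\Big|>\varepsilon\Big\{\sum_lw(x_l)+\sum_lw(y_l)\Big\}. \tag{A.2}$$

*Proof.* A nonzero linear combination of the $m$ functions $t^v/w(t)$, $1\le v\le m$, has at most $m-1$ zeros in $[1,\rho]$. The alternation theorem (Cheney, 1966, Chapter 3) therefore applies. It gives points $t_0<\dots<t_m$ at which the signed error of the best approximation in (2) has modulus $E_m(g,w)$ and alternating signs.

Put

$$\omega_i=\frac1{t_i\prod_{j\ne i}(t_i-t_j)} .$$

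These weights alternate in sign. For $1\le v\le m$, the sum $\sum_i\omega_it_i^v$ is an $m$th divided difference of $t^{v-1}$, so it vanishes. Consequently

$$\Big|\sum_i\omega_ig(t_i)\Big|=E_m(g,w)\sum_i|\omega_i|w(t_i)>\varepsilon\sum_i|\omega_i|w(t_i).$$

Move the $t_i$ to nearby rational points of $[1,\rho]$ and recompute the weights. The strict inequality between the outer terms persists, and the $m$ sums still vanish. Now scale the weights to integers. Let $x$ contain $\omega_i$ copies of $t_i$ when $\omega_i>0$, and let $y$ contain $-\omega_i$ copies of $t_i$ when $\omega_i<0$. ∎

The second lemma says that planting cliques increases the acceptance probability of an efficient test by at most a fixed polynomial factor, up to a negligible term. Crucially, this factor does not depend on the size of the test. Let $Q_{s_1,\dots,s_r}$ be obtained from $Q_0$ by planting uniformly placed disjoint cliques of sizes $s_1,\dots,s_r$.

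**Lemma 2.** *Assume $\mathrm{PC}_q$. Fix $\eta\in(0,1/2)$, constants $c,\beta>0$ and an integer $r\ge1$. For all large $N$, every test $\tau$ of size at most $N^c$, and all $s_1,\dots,s_r\le N^{1/2-\eta}$,*

$$Q_{s_1,\dots,s_r}(\tau)\le(2N)^rQ_0(\tau)+N^{-\beta}.$$

*Proof.* For $F\ge0$, write $\mathrm{Ent}(F)=\mathbb E(F\log F)-\mathbb EF\log\mathbb EF$. This is convex in $F$. It is at most $\pi\log(1/\pi)$ when $F\le1$ has mean $\pi$.

We use Shearer's inequality for relative entropy; see Madiman and Tetali (2010). Let $F$ be a function of independent variables $X_e$. Let $\mathcal E$ be an independent random set containing each index with probability at most $\zeta$. Then

$$\mathbb E_{\mathcal E}\,\mathrm{Ent}\{\mathbb E(F\mid X_{\mathcal E})\}\le\zeta\,\mathrm{Ent}(F). \tag{A.3}$$

To see this, normalize $F$ to a density. The chain rule writes $\mathrm{Ent}(F)$ as a sum of nonnegative terms $\Delta_e$, the conditional relative entropies of $X_e$ given all earlier variables. By convexity, the relative entropy of the marginal on $\mathcal E$ is at most $\sum_{e\in\mathcal E}\Delta_e$.

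*One clique.* We first show that $Q_s(\tau)\le NQ_0(\tau)+N^{-\beta}$. Suppose instead that for infinitely many $N$ there are $\tau$ and $s\le N^{1/2-\eta}$ with

$$\pi:=Q_s(\tau)>NQ_0(\tau)+N^{-\beta}.$$

Then $s\ge2$. By first permuting the vertices at random, we may assume that the acceptance probability $\tau(A)$ is invariant under relabeling.

Put $S=\lfloor N^{1/2-\eta/2}\rfloor$ and $\phi=s/S\le2N^{-\eta/2}$. Given a graph, perform $\lceil N^{3/4}/\pi\rceil$ independent rounds of the following steps.

1. Form a set $V$ by keeping each vertex independently with probability $\phi$.
2. Redraw every pair not contained in $V$ from $\mathrm{Bernoulli}(q)$.
3. Run $\tau$ on the resulting graph.

Accept if any round accepts. This test is efficient, since $\pi>N^{-\beta}$. Under $Q_0$, each round sees a graph with law $Q_0$. So the test accepts with probability at most $(N^{3/4}+1)/N\to0$.

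Under $Q_S$, fix the location $\Lambda$ of the clique. The event $|V\cap\Lambda|=s$ has probability at least $1/(S+1)$, because $s$ is a mode of $\mathrm{Binomial}(S,\phi)$. For such a set $V$, let $u_V(A)$ be the probability that the round accepts. Let $u(A)$ be the average of $u_V(A)$ conditional on this event.

Write $\Lambda_0=V\cap\Lambda$. Let $F$ be $\tau$ with all pairs inside $\Lambda_0$ set to one, viewed as a function of independent $\mathrm{Bernoulli}(q)$ variables on the other pairs. By invariance, $\mathbb EF=\pi$. A pair inside $V$ but not inside $\Lambda_0$ is not inside $\Lambda$. Hence $u_V$ is the conditional expectation of $F$ given the pairs inside $V$, and it has mean $\pi$.

By invariance again, $\mathrm{Ent}(u_V)$ depends only on $t=|V\setminus\Lambda|$. In computing it, we may replace $V\setminus\Lambda$ by a uniformly random $t$-subset of the complement of $\Lambda_0$. Every variable of $F$ has an endpoint outside $\Lambda_0$, so it is then retained with probability at most $t/(N-s)$. By (A.3),

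$$\mathrm{Ent}(u_V)\le\frac t{N-s}\,\pi\log\frac1\pi .$$

The mean of $t$ is $\phi(N-S)$, so convexity gives $\mathrm{Ent}(u)\le\phi\pi\log(1/\pi)$. Pinsker's inequality now yields

$$\mathbb E|u(A)/\pi-1|\le\sqrt{2\phi\beta\log N}\to0 .$$

Thus $u(A)\ge\pi/2$ with probability tending to one. On that event, all rounds reject with probability at most $\exp[-N^{3/4}/\{2(S+1)\}]\to0$. The test distinguishes $Q_S$ from $Q_0$ with vanishing error along an infinite sequence of $N$. This contradicts $\mathrm{PC}_q$.

*Several cliques.* Let $\tau_i$ plant uniformly placed disjoint cliques of sizes $s_1,\dots,s_{i-1}$ in its input and then run $\tau$. Then $Q_0(\tau_i)=Q_{s_1,\dots,s_{i-1}}(\tau)$.

Under $Q_{s_i}$, the new cliques miss the hidden one with probability at least $1-rN^{-2\eta}\ge1/2$. Conditionally on this event, the graph has law $Q_{s_1,\dots,s_i}$. Apply the one-clique bound to $\tau_i$, with a larger $c$ and with $\beta+r$ in place of $\beta$:

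$$Q_{s_1,\dots,s_i}(\tau)\le2Q_{s_i}(\tau_i)\le2N\,Q_{s_1,\dots,s_{i-1}}(\tau)+2N^{-\beta-r}.$$

Iterating over $i=1,\dots,r$ proves the lemma. ∎

The third lemma bounds the effect of one exchange. Its second step uses the projection and thinning device of Nagda and Raghavendra (2025).

**Lemma 3.** *Fix $x,y$ as in Lemma 1, $\eta\in(0,1/6)$, and $c,\beta>0$. Let $a,b$ satisfy (1) with $b\ge N^{-c}$, and let $1/N\le\theta\le N^{-1/2-3\eta}$. Let $\tau$ be a test on $N$ vertices. Suppose that either*

*(i) $\mathrm{PC}_q$ holds and $\tau$ has size at most $N^c$, or*

*(ii) $\lambda^2N\theta\le N^{-3\eta}$.*

*Then, for all large $N$, uniformly in $a,b,\theta,\tau$,*

$$|P_{N,\theta x}(\tau)-P_{N,\theta y}(\tau)|\le C\lambda^m(\theta\sqrt N)^{m+1}+N^{-\beta}.$$

*Proof.* Let $f(A)\in[0,1]$ be the acceptance probability of $\tau$, and let $P_0$ be the Erdős–Rényi law with edge probability $b$. The functions

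$$\chi_H=\prod_{e\in H}\frac{A_e-b}{\sqrt{b(1-b)}}$$

form an orthonormal basis of $L^2(P_0)$. Write $f=\sum_H\hat f_H\chi_H$, so that $\sum_H\hat f_H^2\le1$. Let $r$ bound the lengths of $x$ and $y$. Fix an integer $d>m$ with $\eta(d+1)\ge r/2+\beta+1$, and put

$$f_d=\sum_{v(H)\le d}\hat f_H\chi_H .$$

*Step 1: small subgraphs.* By (A.1), $\mathbb E_{\theta x}\chi_H=\lambda^{|H|}\theta^{v(H)}\mu_H(x)$. This is unchanged when $x$ is replaced by $y$, unless some component of $H$ has at least $m+1$ vertices. In that case $|H|\ge m$.

There are at most $CN^v$ graphs with $v(H)=v\le d$. Since $\lambda$ is bounded and $N\theta^2\le1$, the Cauchy–Schwarz inequality gives

$$|\mathbb E_{\theta x}f_d-\mathbb E_{\theta y}f_d|^2\le C\lambda^{2m}\sum_{v=m+1}^d(N\theta^2)^v\le C\lambda^{2m}(N\theta^2)^{m+1}.$$

It remains to show that $|\mathbb E_{\theta x}(f-f_d)|\le N^{-\beta}/2$. The same argument applies to $y$.

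*Step 2: thinning.* Put $\phi=N^{-\eta}$ and $\theta'=\theta/\phi$. Thin a graph by keeping each vertex independently with probability $\phi$, and redrawing from $\mathrm{Bernoulli}(b)$ every pair with an endpoint that was not kept. This maps $P_{N,\theta'x}$ to $P_{N,\theta x}$.

The associated Markov operator $\mathcal T$ satisfies $\mathcal T\chi_H=\phi^{v(H)}\chi_H$. So $\psi:=\mathcal T(f-f_d)$ obeys

$$\mathbb E_{\theta x}(f-f_d)=\mathbb E_{\theta'x}\psi,\qquad \mathbb E_0\psi^2\le\phi^{2d+2}. \tag{A.4}$$

Because $d$ is fixed and $b\ge N^{-c}$, we have $1+|f_d|\le B$ for some $B=N^{O(1)}$. In particular $|\psi|\le B$.

Let $\bar s=N^{1+2\eta}\theta$, which lies in $[N^{2\eta},N^{1/2-\eta}]$. Under $P_{N,\theta'x}$, the number of affiliated vertices is binomial with mean $O(N^{-\eta}\bar s)$. For large $N$ it exceeds $\bar s$ with probability at most $e^{-\bar s}$. That event contributes at most $Be^{-\bar s}=o(N^{-\beta})$ to $|\mathbb E_{\theta'x}\psi|$.

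Condition on community sizes $\mathbf s=(s_1,s_2,\dots)$ with sum at most $\bar s$, and call the conditional law $P_{\mathbf s}$. By the choice of $d$, it suffices to prove

$$|\mathbb E_{\mathbf s}\psi|\le2(2N)^{r/2}\phi^{d+1}. \tag{A.5}$$

*Step 3: case (i).* The polynomially many coefficients of $f_d$ can be stored in a circuit. Given $A$, evaluate the output of $\tau$ minus $f_d$ on $\lceil B^2\phi^{-2d-2}\rceil$ independent thinnings of $A$. Let $\hat\psi$ be the average. It is efficiently computable, and

$$\mathbb E(\hat\psi\mid A)=\psi(A),\qquad|\hat\psi|\le B,\qquad\mathbb E_0\hat\psi^2\le2\phi^{2d+2}.$$

Consider the map that replaces each present edge by a $\mathrm{Bernoulli}(a)$ variable and each absent edge by a $\mathrm{Bernoulli}\{(b-qa)/(1-q)\}$ variable. It is well defined by (1). It sends $Q_0$ to $P_0$ and $Q_{\mathbf s}$ to $P_{\mathbf s}$.

Define a test that applies this map, computes $\hat\psi$, and accepts with probability $\hat\psi^2/B^2$. Apply Lemma 2 to it, choosing the exponent so that the additive term is at most $\phi^{2d+2}/B^2$. We obtain

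$$(\mathbb E_{\mathbf s}\psi)^2\le\mathbb E_{\mathbf s}\hat\psi^2\le2(2N)^r\phi^{2d+2}+\phi^{2d+2},$$

which implies (A.5).

*Step 4: case (ii).* Take two independent placements of communities of sizes $\mathbf s$. Let $\Omega\le\bar s$ count the vertices affiliated in both. Let $\nu\le\Omega^2$ count the pairs that share a community in both. The second moment of $dP_{\mathbf s}/dP_0$ under $P_0$ equals $\mathbb E(1+\lambda^2)^\nu$.

We have $\lambda^2\bar s\le1$. Moreover, any $j$ given vertices are all affiliated in the second placement with probability at most $(\bar s/N)^j$. Hence

$$\mathbb E(1+\lambda^2)^\nu\le\mathbb Ee^{\Omega}\le\{1+(e-1)\bar s/N\}^{\bar s}\le4$$

for large $N$. The Cauchy–Schwarz inequality and (A.4) give (A.5). ∎

*Proof of Proposition 2.* Take $x,y$ from Lemma 1. Let $\sigma=\sum_lx_l=\sum_ly_l$ and

$$L=\lceil k(1-1/\log n)/\sigma\rceil.$$

For $0\le i\le L$, let $p^{(i)}$ consist of $i$ copies of $y/k$ followed by $L-i$ copies of $x/k$. For large $n$, all these vectors lie in $\mathcal P$. Let $\tau$ be a test, assumed efficient in case (i).

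The vectors $p^{(i-1)}$ and $p^{(i)}$ share $L-1$ copies. A vertex falls outside the shared communities with probability

$$\xi=1-(L-1)\sigma/k\ge1/\log n.$$

Condition on which vertices lie in the shared communities and on their labels. This information has the same law under both models. The number $N$ of remaining vertices is at least $n/(2\log n)$, except with probability at most $e^{-n/(8\log n)}$.

The graph on the remaining vertices has law $P_{N,\theta x}$ in one model and $P_{N,\theta y}$ in the other, where

$$\theta=1/(k\xi)\in[1/k,\ (\log n)/k].$$

All other edges are independent of that graph and have the same known law in both models. Sampling them and running $\tau$ defines a test on $N$ vertices, of polynomial size in case (i).

Uniformly over these values of $N$, we have $\theta=N^{-\alpha+o(1)}$ and $\lambda^2N\theta=N^{1-\alpha-\gamma+o(1)}$. So Lemma 3 applies with $\beta=2$, a small fixed $\eta$, and a large fixed $c$. Summing over the $L\le k$ exchanges gives

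$$|P_{n,p^{(0)}}(\tau)-P_{n,p^{(L)}}(\tau)|\le Ck\lambda^m\Big(\frac{\sqrt n\log n}k\Big)^{m+1}+o(1)=C(\log n)^{m+1}\sqrt{n\cdot\mathrm{snr}^m}+o(1).$$

This tends to zero because $m\kappa>1$.

By (A.2), the intervals $G(p)\pm\varepsilon W(p)$ for $p=p^{(0)}$ and $p=p^{(L)}$ are disjoint. Let $\tau$ accept when $\hat G$ lies in the first interval. The two failure probabilities of $\hat G$ then sum to at least

$$1-P_{n,p^{(0)}}(\tau)+P_{n,p^{(L)}}(\tau)=1-o(1).\qquad∎$$

### Proof of Proposition 3

Regard each unaffiliated vertex as a singleton block of the true partition. Score a partition of the vertices by the sum of $A_e-(a+b)/2$ over all pairs $e$ within its blocks, and choose a maximizer.

Condition on the labels. Suppose a partition disagrees with the truth on $d$ pairs. Its score minus the true score is a sum of $d$ independent bounded variables, each with mean $-(a-b)/2$ and variance at most $a$. By Bernstein's inequality and (1), this difference is nonnegative with probability at most $\exp(-d\lambda^2/C)$.

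There are at most $n^n$ partitions. So, with probability tending to one, the maximizer satisfies

$$d\le Cn\lambda^{-2}\log n=o(n^2/k),$$

where we used $\alpha+\gamma<1$.

Put $s=n/k$. Let $B_i$ and $\hat B_i$ be the sizes of the true and estimated blocks containing $i$. Then $\sum_i|\hat B_i-B_i|\le2d=o(ns)$. Define $\bar g(t)=g(t)/t$ on $[1,\rho]$, and extend it continuously by constants on either side. Our estimator is

$$\hat G=\frac1s\sum_{i=1}^n\bar g(\hat B_i/s).$$

Since $\bar g$ is bounded and uniformly continuous, replacing $\hat B_i$ by $B_i$ changes $\hat G$ by $o(k)$. The unaffiliated vertices number $o_P(n)$, so they contribute $o_P(k)$. By Chernoff's bound, every community $l$ has size $\{1+o_P(1)\}np_l$, uniformly in $l$. It therefore contributes $g(kp_l)+o_P(1)$. Hence $\hat G=G(p)+o_P(k)$ uniformly over $\mathcal P$, while $W(p)\ge k/C$. ∎

### Proof of Proposition 5

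We use the recursion of Rush et al. (2023), which extends that of Schramm and Wein (2022). Put $D=\lfloor(\log n)^{2-\delta}\rfloor$. Define numbers $t_H$ by the triangular system

$$\mu_H(p)=\sum_{J\subseteq H}t_J\,\mu_{H\setminus J}(p'), \tag{A.6}$$

so that $t_\emptyset=1$. Under $p'$, let $X_e\in\{a,b\}$ be the mean of $A_e$ given the labels, and put

$$Z=\sum_{1\le|J|\le D}(a-b)^{|J|}t_J\prod_{e\in J}\frac{A_e-X_e}{X_e(1-X_e)} .$$

For $|H|\le D$, conditioning on the labels and using (A.6) gives

$$\mathbb E_{p'}\Big\{Z\prod_{e\in H}(A_e-b)\Big\}=(a-b)^{|H|}\{\mu_H(p)-\mu_H(p')\}.$$

Also $\mathbb E_{p'}Z=0$. By (A.1), it follows that $\mathbb E_pf-\mathbb E_{p'}f=\mathrm{cov}_{p'}(f,Z)$ whenever $f$ has degree at most $D$. The terms of $Z$ are orthogonal given the labels, and $X_e(1-X_e)\ge b(1-a)$. Therefore

$$\mathbb E_{p'}Z^2\le\sum_{1\le|H|\le D}(C\lambda^2)^{|H|}t_H^2. \tag{A.7}$$

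We need three properties of $t_H$.

First, $t_H$ is multiplicative over vertex-disjoint unions. Indeed $\mu_H$ is multiplicative, so the product of the solutions on two vertex-disjoint graphs solves (A.6) on their union.

Second, $t_H=0$ when $H\neq\emptyset$ and $v(H)\le m$. In that case $\mu_J(p)=\mu_J(p')$ for all $J\subseteq H$.

Third, let $\mathrm{rk}(H)$ be $v(H)$ minus the number of components. Then

$$|t_H|\le|H|^{|H|}(\rho/k)^{\mathrm{rk}(H)}.$$

To see this, note that $\mu_H(p)$ and $\mu_H(p')$ lie in $[0,(\rho/k)^{\mathrm{rk}(H)}]$, and that $\mathrm{rk}(J)+\mathrm{rk}(H\setminus J)\ge\mathrm{rk}(H)$. The bound follows from (A.6) by induction on $\ell=|H|$, since

$$\sum_{j<\ell}\binom\ell jj^j\le\sum_{j<\ell}\binom\ell j(\ell-1)^j\le\ell^\ell.$$

By the first two properties, the right side of (A.7) is at most $e^\Gamma-1$. Here $\Gamma$ is the same sum restricted to connected graphs with at least $m+1$ vertices.

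There are at most $n^v(D+1)^{2\ell}$ connected graphs with $v$ vertices and $\ell\le D$ edges. Since $\ell\ge v-1$ and $\lambda$ is bounded, they contribute at most

$$n\,(\rho^2\,\mathrm{snr})^{v-1}(CD^4)^{\ell}.$$

Moreover $\ell\le\min\{D,(v-1)^2\}\le(v-1)\sqrt D$, and $(CD^4)^{\sqrt D}=n^{o(1)}$. Hence

$$\Gamma\le Dn\sum_{v\ge m+1}\big(n^{-\kappa+o(1)}\big)^{v-1}=n^{1-m\kappa+o(1)}\to0 .$$

Thus $\mathbb E_{p'}Z^2\le n^{1-m\kappa+o(1)}$, and the Cauchy–Schwarz inequality completes the proof. ∎
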